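\documentclass[reqno]{amsart}
\usepackage{amsthm,amssymb,amsfonts,array}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{nothing}[theorem]{}
\newtheorem{example}[theorem]{Example}

\def\C{{\mathcal C}}
\def\O{{\mathcal O}}
\def\J{{\mathcal J}}
\def\cH{{\mathcal H}}
\def\A{{\mathbb A}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fm{{\mathfrak m}}
\def\ini{{\rm in}\,}
\def\prf{\noindent{\it Proof.}\ }
\def\eop{\quad$\square$\medskip}

\begin{document}

\title[Rational Singularities of Commuting Varieties]
{Rational Singularities of\\ Commuting Varieties of Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\C_n$ be the variety of pairs of commuting $n\times n$ matrices over an algebraically closed field of characteristic zero. We prove that $\C_n$ has rational singularities if and only if $n\leqslant 20$. We also prove that the nested Hilbert scheme $S^{[N,N+n]}$ of a smooth surface $S$ has rational singularities whenever $\min(n,N)\leqslant 20$. Both statements are deduced from an inequality between log discrepancies and orders of vanishing of alternating polynomials on configurations of points in the plane.
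\end{abstract}

\maketitle

\section{\bf Introduction}

\begin{nothing}
Fix an algebraically closed field $k$ of characteristic zero and put
\[
\C_n:=\{(X,Y)\in{\mathfrak{gl}}_n\times{\mathfrak{gl}}_n\mid [X,Y]=0\}.
\]
This variety is irreducible \cite{MT}. Popov \cite{P} showed that its singular locus has codimension at least $4$, in support of the conjecture that $\C_n$ is normal. Ginzburg \cite{G} proved that its normalization is Cohen--Macaulay. Recently Sempliner and Yang \cite{SY} settled the conjecture:
\begin{equation}\label{SY}
\text{the scheme defined by $[X,Y]=0$ is normal and Cohen--Macaulay.}
\end{equation}

The next question about the singularities of $\C_n$ is whether they are rational. In this paper we answer it for every $n$.
\end{nothing}

\begin{theorem}\label{main}
The variety $\C_n$ has rational singularities if and only if $n\leqslant 20$.
\end{theorem}

\begin{corollary}\label{cor}\
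\begin{enumerate}
\item[\rm(i)] For every $n$, the variety $\C_n$ has a rational singularity at each pair whose joint eigenvalues have multiplicities $\leqslant 20$.
\item[\rm(ii)] The variety of commuting pairs in ${\rm GL}_n$ has rational singularities if and only if $n\leqslant 20$.
\item[\rm(iii)] For $n\leqslant 20$, the Quot scheme of length $n$ quotients of a vector bundle on a smooth surface has rational singularities.
\end{enumerate}
\end{corollary}

\begin{nothing}
We study $\C_n$ through another variety with the same singularities. For a smooth surface $S$, let $S^{[N]}$ be the Hilbert scheme of $N$ points, and let $S^{[N,N+n]}$ be the scheme of nested pairs of subschemes of lengths $N$ and $N+n$. It is smooth for $n=1$ \cite{Ch}. Ramkumar and Sammartano \cite{RS} proved that it has rational singularities for $N=2$, and Ryan and Taylor \cite{RT} proved that $S^{[N,N+1,N+2]}$ is klt.
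\end{nothing}

\begin{theorem}\label{nested}
If $\min(n,N)\leqslant 20$, then $S^{[N,N+n]}$ has rational singularities. If $n\geqslant 21$ and $N\geqslant 36$, then it does not.
\end{theorem}

\begin{nothing}\label{defs}
Both theorems come from the following statement on configurations of points. Let $Q=P\sqcup P'$ be a finite set with $|P|=n$ and $|P'|=N$. Let $Y=(\A^2)^Q$, with coordinates $p_l=(x_l,y_l)$, $l\in Q$. For $B\subseteq Q$ and a set $\nu$ of $|B|$ monomials in $x,y$, put $\Delta_\nu:=\det(f(p_l))_{f\in\nu,\,l\in B}$. For a divisorial valuation $v$ over $Y$, let $A(v)$ be its log discrepancy, and put
\[
\delta_B(v):=\min_\nu v(\Delta_\nu),\qquad
\psi(v):=\delta_Q(v)-\delta_P(v)-\delta_{P'}(v).
\]
\end{nothing}

\begin{theorem}\label{ineq}
If $n\leqslant 20$, then $A(v)>\psi(v)$ for every $N$ and every $v$.
\end{theorem}

\begin{example}\label{ex}
Let $n\geqslant 21$ and $N\geqslant 36$. Let $v$ be the order of vanishing along the subspace on which $21$ chosen points of $P$ and $36$ chosen points of $P'$ all coincide. Then $A(v)=2\cdot 56=112$. The least total degrees of $57$, $21$, and $36$ distinct monomials are $350$, $70$, and $168$. Hence $\psi(v)=350-70-168=112$, and the inequality of Theorem \ref{ineq} fails. \quad$\square$
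\end{example}

\begin{nothing}
The negative parts of Theorems \ref{main} and \ref{nested} rest on this one valuation. The substance of the paper is the positive part, where all valuations have to be considered.

We take a smallest counterexample to Theorem \ref{ineq} and vary it in two ways. Deleting a point shows that the limit ideals of $P$ and $P'$ contain a multiplier ideal of the limit ideal of $Q$. Rescaling the plane with arbitrary weights gives a lower bound for a certain sum of $n$ degrees. For suitable weights the first fact yields an upper bound for the same sum, and the two bounds are incompatible. For equal weights they are $103$ and $100$ if $n=20$; both would be $110$ if $n=21$.

Several ingredients are borrowed. The relation between the $\Delta_\nu$ and Hilbert schemes is due to Haiman \cite{Hai}, and Scala \cite{Sc} used the log canonical threshold of the ideal they generate to study isospectral Hilbert schemes. Twisting valuations by a torus is a standard device in K-stability \cite{Li}. Multiplier ideals are estimated by passing to initial ideals in \cite{FEM}. Our choice of coordinates is modeled on Varchenko's adapted coordinates \cite{V}.

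The argument uses Hilbert schemes in an essential way. It does not treat simple Lie algebras of types other than ${\sf A}$.
\end{nothing}

\begin{nothing}{\it Notational conventions.}

A {\it valuation over} a variety $X$ is $v=q\cdot{\rm ord}_E$, where $q>0$ is rational and $E$ is a prime divisor on a smooth variety with a birational morphism to $X$.

For a rational form $\eta$ of top degree, $A_\eta(v):=q({\rm ord}_E\,\eta+1)$. This number does not change when $v$ is extended to a finite extension of $k(X)$. On $Y$ we have $A=A_\omega$, where $\omega:=\bigwedge_l dx_l\wedge dy_l$.

$\J(\fa^\lambda)$ is the multiplier ideal, and $\J^-(\fa):=\J(\fa^\lambda)$ for $\lambda<1$ close to $1$.

$s_\rho(n)$ is the least value of $\sum(i+\rho j)$ over sets of $n$ points $(i,j)\in{\mathbb Z}_{\geqslant0}^2$. It is a concave function of $\rho$.

$t_+:=\max(t,0)$.
\end{nothing}

\section{\bf Nested Hilbert schemes}

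\begin{nothing}\label{lengths}
Let $v={\rm ord}_E$ be a valuation over $Y$ with valuation ring $\O$. For $B\subseteq Q$, let $I_B$ and $R_B$ be the kernel and the image of the evaluation map $\O[x,y]\to\O^B$, $f\mapsto(f(p_l))$. Then $\delta_B(v)$ is the length of $\O^B/R_B$. Therefore
\begin{gather}
\psi(v)={\rm length}\,\bigl((R_P\oplus R_{P'})/R_Q\bigr)\geqslant0,\label{psi}\\
\delta_B(v)-\delta_{B\setminus l}(v)=\min\{v(f(p_l))\mid f\in I_{B\setminus l}\}\quad\text{for } l\in B.\label{incr}
\end{gather}
\end{nothing}

\begin{nothing}
In this section $S=\A^2$ and $Z=S^{[N,N+n]}$. A point of $Z$ is a pair of ideals $I''\subseteq I'$ of $k[x,y]$ of colengths $N+n$ and $N$. Let $\widetilde Z\to Z$ be the ${\rm GL}_n$-torsor of bases of $I'/I''$. Multiplication by $x$ and $y$ defines a morphism
\[
\varphi\colon\widetilde Z\to\C_n.
\]
\end{nothing}

\begin{lemma}\label{smooth}\
\begin{enumerate}
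\item[\rm(i)] The morphism $\varphi$ is smooth. For suitable $N$, its image contains $(0,0)$.
\item[\rm(ii)] The scheme $Z$ is normal, Cohen--Macaulay, and irreducible.
\end{enumerate}
\end{lemma}

\prf Let $\Lambda_1\to\Lambda$ be a surjection of Artin local $k$-algebras. Let $I''\subseteq I'$ be a $\Lambda$-point of $Z$, and let $M_1$ be a $\Lambda_1[x,y]$-module, flat over $\Lambda_1$, that lifts $M=I'/I''$. We have to lift the pair of ideals, and may do so in the completion at each point of the support of $I''$.

There $I'$ is the cokernel of a Hilbert--Burch matrix $\Phi$, and the cokernel of any lift of $\Phi$ is an ideal defining a flat lift of the subscheme \cite[\S8]{Har}. Let $F\to I'$ be the corresponding free cover. Lift $F\to M$ to a surjection $F_1\to M_1$ with $F_1$ free. As $M_1$ is flat, the kernel of $F_1\to M_1$ maps onto the kernel of $F\to M$. So $\Phi$ has a lift $\Phi_1$ with columns in the former kernel. Then $I_1':={\rm Coker}\,\Phi_1$ maps onto $M_1$, and we let $I_1''$ be the kernel. Thus $\varphi$ is smooth. To obtain $(0,0)$, take $I'=(x,y)^j$ and $I''\supseteq(x,y)^{j+1}$ with $j\geqslant n$. This proves (i).

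By (i) and \eqref{SY}, the scheme $Z$ is normal and Cohen--Macaulay, and the locus where $I'/I''$ is supported at $n$ distinct points is dense. \'Etale locally this locus is a product of schemes $S^{[j]}$ and $S^{[j,j+1]}$, which are irreducible \cite{Ch}. Hence pairs of reduced subschemes are dense in $Z$; whence (ii). \eop

\begin{lemma}\label{criterion}
The following are equivalent:
\begin{enumerate}
\item[\rm(a)] $Z$ has rational singularities;
\item[\rm(b)] $A(v)>\psi(v)$ for every valuation $v$ over $Y$.
\end{enumerate}
\end{lemma}

\prf Let $\Gamma$ be the normalization of the closure in $S^{[n]}\times S^{[N]}\times S^{[N+n]}$ of the set of triples $(I,I',I\cap I')$ with $I$ and $I'$ of disjoint supports. We have proper birational morphisms
\[
S^{[n]}\times S^{[N]}\longleftarrow\Gamma\overset{\pi}{\longrightarrow}Z.
\]
Both are isomorphisms over the set of pairs of disjoint cycles in ${\rm Sym}^nS\times{\rm Sym}^NS$. Let $\partial\Gamma$ be the part of $\Gamma$ lying over the complement of this set.

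We find the divisors in $\partial\Gamma$. Stratify pairs of cycles by their multiplicities $(a,b)$ at the distinct points of the support. The punctual Hilbert scheme of length $j$ is irreducible of dimension $j-1$ \cite{B}. A point with $ab=0$ contributes at most $a+b+1$ to the dimension of the preimage of a stratum, and so at least $a+b-1$ to its codimension. A point with $ab\neq0$ contributes at most
\[
2+(a-1)+(b-1)+(a+b-1)=2(a+b)-1
\]
to the dimension. Equality requires $a=b=1$, since otherwise the condition $I''\subseteq I\cap I'$ is nontrivial.

So $\partial\Gamma$ contains only one prime divisor $D$. At its general point, one point of the first cycle equals one point of the second, and there are no other coincidences. There $\pi$ is an isomorphism, and $\Gamma$ is \'etale locally the product of an affine space and the blow-up of the diagonal of $S\times S$. In particular, $\pi$ contracts no divisor.

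The variety $S^{[n]}\times S^{[N]}$ carries a nowhere vanishing top form $\sigma$ whose pullback to $Y$ is $\omega$, see \cite{Hai}. The local description shows that the divisor of $\sigma$ on $\Gamma$ is $D$. It also shows that $D$ is the divisor of the determinant of the map of vector bundles
\[
k[x,y]/I''\longrightarrow k[x,y]/I\oplus k[x,y]/I'.
\]
Hence $D$ is Cartier and $\omega_Z=\pi_*\O_\Gamma(D)\cdot\sigma$. Moreover, $\O_\Gamma(D)$ differs from the globally generated line bundle $\det(k[x,y]/I)$ by a pullback from $Z$. So, locally on $Z$, it is generated by sections of $\omega_Z$.

Consequently, for a valuation $v$ over $Z$, the least value of $A_\eta(v)$ for sections $\eta$ of $\omega_Z$ near the center of $v$ is $A_\sigma(v)-v(D)$. Extend $v$ to $k(Y)$. By \eqref{psi} this number is $A(v)-\psi(v)$, and every valuation over $Y$ is such an extension. By Kempf's criterion \cite[Lemma 5.12]{KM}, a normal Cohen--Macaulay variety has rational singularities if and only if local sections of its canonical sheaf acquire no poles on a resolution. This completes the proof. \eop

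\section{\bf Extremal valuations}

\begin{nothing}\label{setup}
In Sections 3--5 we assume that Theorem \ref{ineq} is false, and we fix a counterexample $(n,N)$ with $n\leqslant20$ and $n+N$ minimal. Clearly, $n,N\geqslant1$.

On a common log resolution of the three ideals defining $\delta_Q,\delta_P,\delta_{P'}$, the function $\psi$ is given by an effective divisor with normal crossings. So the minimum $c$ of $A/\psi$ is attained at some $v={\rm ord}_E$, and
\begin{equation}\label{c}
A(v)=c\,\psi(v),\qquad 0<c\leqslant1.
\end{equation}
We fix this $v$ and use the notation of Subsection \ref{lengths}. Let $t$ be a uniformizer of $\O$, let $K$ be the residue field, and let $\bar I_B\subseteq K[x,y]$ be the image of $I_B$. It has colength $|B|$.
\end{nothing}

\begin{lemma}\label{cluster}
We have $|Q|\geqslant3$, and all the points $p_l$ are congruent modulo $t$.
\end{lemma}

\prf If $|Q|=2$, then $\psi$ is the order of the ideal of the diagonal, so $A\geqslant2\psi$. Suppose that $Q=Q_1\sqcup Q_2$, where the parts are nonempty and have disjoint reductions modulo $t$. By the Chinese remainder theorem, $\psi(v)=\psi_1(v)+\psi_2(v)$, where $\psi_i$ is the function attached to $Q_i$. By minimality $A>\psi_i$ over $(\A^2)^{Q_i}$. Taking the product of log resolutions, we obtain $A>\psi_1+\psi_2$ over $Y$, contrary to \eqref{c}. \eop

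We translate $\A^2_\O$ so that one of the points, $p_1$, becomes the origin. Then the ideals $\bar I_Q,\bar I_P,\bar I_{P'}$ are primary to $\fm=(x,y)$.

\begin{nothing}
We shall use the restriction theorem \cite[Theorem 9.5.1]{L} in the following form. Let $H=\{t=0\}$ be a smooth hypersurface in a smooth variety, let $\fa$ be an ideal not vanishing on $H$, and let $0<\varepsilon\leqslant1$. Then
\begin{equation}\label{restr}
\J\bigl(H,(\fa|_H)^\lambda\bigr)\subseteq\J(\fa^\lambda\cdot t^{1-\varepsilon})|_H.
\end{equation}
\end{nothing}

\begin{lemma}\label{delete}
$\J^-(\bar I_Q)\subseteq\bar I_P\cap\bar I_{P'}$.
\end{lemma}

\prf Let $B$ be $P$ or $P'$, and let $l\in B$. By Lemma \ref{cluster} the restriction $v'$ of $v$ to the function field of $(\A^2)^{Q\setminus l}$ is nontrivial, so it is a valuation over that variety. Put
\[
A_l:=A(v)-A(v'),\quad D_l:=\delta_Q(v)-\delta_{Q\setminus l}(v),\quad
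c_l:=\delta_B(v)-\delta_{B\setminus l}(v).
\]
By minimality $A(v')>\psi(v')$, whereas $A(v)\leqslant\psi(v)$. Hence
\begin{equation}\label{gain}
D_l-A_l\geqslant c_l+1.
\end{equation}

Choose smooth affine models $U$ and $U'$ on which $v$ and $v'$ are centered at divisors. After shrinking, the projection $U\to U'$ is given in \'etale local coordinates by
\[
(t,u,z_1,z_2)\mapsto(t^j,u).
\]
Comparing volume forms, we see that the Jacobian of $p_l$ with respect to $z=(z_1,z_2)$ has order $A_l$ in $t$.

Near the diagonal $z=z'$, the normalization of $U\times_{U'}U$ is smooth, with coordinates $(t,u,z,z')$. It maps birationally to $U\times\A^2$ by
\[
(t,u,z,z')\mapsto\bigl((t,u,z),\,p_l(t,u,z')\bigr).
\]
Its divisor $t=0$ defines a valuation $w$ over $U\times\A^2$ with $w(t)=1$ and with log discrepancy $1+A_l$. The ideal $I_{Q\setminus l}$ is generated by polynomials with coefficients in the valuation ring of $v'$. So \eqref{incr} gives $w(I_Q)\geqslant w(I_{Q\setminus l})\geqslant D_l$. Restriction to the diagonal shows that $v(g(p_l))\geqslant w(g)$ for every $g\in\O[x,y]$.

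By \eqref{restr}, any element of $\J^-(\bar I_Q)$ lifts to some $g\in\J(I_Q^\lambda\cdot t^{1-\varepsilon})\subseteq\O[x,y]$, where we may take $1-\lambda$ and $\varepsilon$ as small as we wish. The definition of the multiplier ideal and \eqref{gain} then yield
\[
v(g(p_l))\geqslant w(g)>\lambda D_l-A_l-\varepsilon>c_l\quad\text{for all }l\in B.
\]
By \eqref{incr} we have $\bigoplus_{l\in B}t^{c_l}\O\subseteq R_B$. Therefore the image of $g$ in $R_B$ lies in $tR_B$, i.e., the reduction of $g$ lies in $\bar I_B$. \eop

\begin{nothing}\label{weights}
Call a system of coordinates of $K[x,y]$ {\it admissible} if, after possibly interchanging $x$ and $y$, it has the form
\[
(x,\;y-\gamma_1x-\gamma_2x^2-\gamma_3x^3),\qquad\gamma_i\in K.
\]
Fix such a system and denote it again by $(x,y)$. Fix coprime positive integers $d,e$ with $1\leqslant\rho:=e/d\leqslant3$, and grade $R:=K[x,y]$ by $\deg x=d$, $\deg y=e$. Let $\ini I$ be the ideal of forms of {\it lowest} degree of the elements of $I$. Put
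\[
\fa:=\ini\bar I_Q,\qquad\fb:=\ini\bar I_{P'}.
\]
Applying \eqref{restr} to the degeneration of $\bar I_Q$ to $\fa$, we get $\J^-(\fa)\subseteq\ini\J^-(\bar I_Q)$. So Lemma \ref{delete} yields
\begin{equation}\label{Ja}
\J^-(\fa)\subseteq\fb\cap\ini\bar I_P.
\end{equation}

Our main object is the function
\[
\xi(w):=\dim(R/\fa)_w-\dim(R/\fb)_{w-d-e},\qquad\text{for which }\sum_w\xi(w)=n.
\]
We put
\begin{gather*}
\Xi:=\frac1d\sum_w w\,\xi(w),\\
U_n(\rho):=s_\rho(n)+(n-1)(1+\rho)-(\rho-1)-(\rho-2)_+.
\end{gather*}
\end{nothing}

\begin{lemma}\label{twist}
$\Xi\geqslant U_n(\rho)$.
\end{lemma}

\prf Lift the $\gamma_i$ to $\O$ and write $p_l-p_1=(\tilde x_l,\tilde y_l)$. On $Y\times\A^3\times\A^1$, with additional coordinates $b_1,b_2,b_3,s$, consider the birational change of coordinates
\[
p_l':=p_1+\Bigl(s^{-d}\tilde x_l,\;s^{-e}\bigl(\tilde y_l-\sum_ib_i\tilde x_l^i\bigr)\Bigr).
\]
Its Jacobian is $s^{-(d+e)(|Q|-1)}$. For a small rational $\varepsilon>0$, let $v_\varepsilon$ be the monomial extension of $v$ with
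\[
v_\varepsilon(s)=\varepsilon,\qquad v_\varepsilon(b_i-\gamma_i)=\varepsilon(e-id)_+.
\]
By Lemma \ref{cluster} it is nonnegative on the new coordinates. Let $\omega'$, $\delta_B'$, $\psi'$ be formed from the points $p_l'$, and let $\eta:=\omega'\wedge db_1\wedge db_2\wedge db_3\wedge ds/s$. Then
\[
A_\eta(v_\varepsilon)=A(v)-\varepsilon C,\qquad C:=(d+e)(|Q|-1)-\sum_{i\geqslant1}(e-id)_+>0.
\]
The inequality $A\geqslant c\psi$ holds over $Y$. Multiplying a log resolution by $\A^3\times\A^1$, we deduce that
\begin{equation}\label{lc}
A_\eta(v_\varepsilon)\geqslant c\,\psi'(v_\varepsilon).
\end{equation}

Since $v_\varepsilon\bigl((b_i-\gamma_i)s^{id-e}\bigr)\geqslant0$, we may replace $b_i$ by $\gamma_i$ when computing $\delta_B'(v_\varepsilon)$. Thus
\[
\delta_B'(v_\varepsilon)=\min_\nu\bigl(v(\Delta_\nu)-\varepsilon\deg\nu\bigr),
\]
where the monomials are taken in the chosen coordinates and $\deg\nu$ is the sum of their degrees. We have $v(\Delta_\nu)\geqslant(\deg\nu)/e$, and $v(\Delta_\nu)=\delta_B(v)$ exactly when $\nu$ is a basis of $R/\bar I_B$. So for small $\varepsilon$ we get $\delta_B'(v_\varepsilon)=\delta_B(v)-\varepsilon W_B$, where
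\[
W_B=\sum_w w\dim(R/\ini\bar I_B)_w
\]
is the largest degree of a monomial basis.

Now \eqref{c} and \eqref{lc} give $W_Q-W_P-W_{P'}\geqslant C/c\geqslant C$. It remains to note that $d\,\Xi=W_Q-W_{P'}-(d+e)N$ and $W_P\geqslant d\,s_\rho(n)$. \eop

\section{\bf Lower bounds for \boldmath$\xi$}

\begin{nothing}
Since $\sum\xi(w)=n$, lower bounds for $\xi$ in small degrees give upper bounds for $\Xi$. To obtain them we have to choose the coordinates and the weights properly.

Let $\alpha$ (respectively, $\beta$) be the least degree of a form in $\fa$ not divisible by $y$ (respectively, by $x$). Put $M:=\max(\alpha,\beta)$. If $\fa$ contains nonzero forms of degree $\leqslant w$, let $F_w$ be their greatest common divisor. Consider the conditions
\begin{enumerate}
\item[(X)] $x^i\notin\fa$ whenever $id<\beta$;
\item[(Y)] $y^j\notin\fa$ whenever $je<\alpha$.
\end{enumerate}
\end{nothing}

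\begin{lemma}\label{choice}
One can choose admissible coordinates and a rational $\rho\in[1,3]$ so that:
\begin{enumerate}
\item[\rm(i)] {\rm(X)} holds, and if $\rho<3$, then {\rm(Y)} holds;
\item[\rm(ii)] if $d=1$ and $w\geqslant M$, then $F_w$ has no factor $x$ or $y-\gamma x^e$ with $\gamma\in K$.
\end{enumerate}
\end{lemma}

\prf For weights $(1,\tau)$ with $\tau>0$ irrational, the initial ideal of $\bar I_Q$ is monomial. Let $x^a$ and $y^b$ be the least powers of the coordinates in it. As $\fm^{|Q|}\subseteq\bar I_Q$, neither this ideal nor the sign of $a-\tau b$ changes while $\tau$ stays between two consecutive fractions $i/j$ with $1\leqslant i,j\leqslant|Q|$.

Let $\rho$ be the supremum of the irrational $\tau<3$ such that $a>\tau b$ in some admissible coordinates. Since $x$ and $y$ may be interchanged, $\rho\geqslant1$. It is one of the above fractions, and we can fix coordinates in which $a>\tau b$ for $\tau$ just below $\rho$.

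For such $\tau$, the number $a$ is the least one with $x^a\in\fa$, and $be=\beta$. This gives (X). For $\tau$ just above $\rho$, we have $ad=\alpha$, and $b$ is the least number with $y^b\in\fa$. Hence, if $\rho<3$, then (Y) holds in {\it all} admissible coordinates.

If $d=1$, replace $y$ by $y-\gamma x^e$, with $\gamma$ chosen to maximize $\alpha$. This does not affect (X), and it gives (ii). \eop

From now on we fix this choice.

\begin{lemma}\label{mult}
Let $F_w^{\rm red}$ be the product of the distinct irreducible factors of $F_w$. Then $\J^-(\fa)$ contains every form $g$ of degree $\geqslant w-d-e$ divisible by $F_w/F_w^{\rm red}$.
\end{lemma}

\prf Multiplier ideals commute with field extensions, so we may assume that $K={\mathbb C}$. Let the forms $f_i$ span the part of $\fa$ of degree $\leqslant w$. It suffices to show that $|g|^2(\sum|f_i|^2)^{-\lambda}$ is integrable near $0$ for $0<\lambda<1$.

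Write points as $(\tau^dx,\tau^ey)$ with $(x,y)$ on the unit sphere $\Sigma$ and $0<\tau\leqslant1$. The forms $f_i/F_w$ have no common zero on $\Sigma$. So, up to a constant, the integral is at most
\[
\int_0^1\tau^{2(\deg g+d+e-\lambda w)-1}\,d\tau\cdot\int_\Sigma|F_w^{\rm red}|^{-2\lambda}.
\]
Both factors are finite, the second because the curve $F_w^{\rm red}=0$ is smooth off the origin and transversal to $\Sigma$. \eop

\begin{nothing}
Put $\ell(w):=\dim R_w$ and $\chi(w):=\ell(w)-\ell(w-d-e)$. Thus $\chi(w)$ is the number of monomials of degree $w$ that are powers of $x$ or of $y$. Let $M'$ be the least $w\geqslant M$ such that $F_w$ is squarefree.
\end{nothing}

\begin{lemma}\label{xi}\
\begin{enumerate}
\item[\rm(i)] Let $0\leqslant w<M$. Then $\xi(w)\geqslant\chi(w)$ if $\rho<3$, and $\xi(w)\geqslant1$ if $\rho=3$.
\item[\rm(ii)] Let $M\leqslant w<M'$. Then $\xi(w)\geqslant\chi(w)$ if $d=1$, and $\xi(w)\geqslant1$ if $d\geqslant2$.
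\item[\rm(iii)] Let $w\geqslant M'$. Then $\xi(w)=\dim(R/\fa)_w$ and $(R/\ini\bar I_P)_{w-d-e}=0$. Moreover, $\xi(w)\geqslant\xi(w+d)$ and $\xi(w)\geqslant\xi(w+e)$.
\end{enumerate}
In particular, $\xi\geqslant0$.
\end{lemma}

\prf We have $\xi(w)=\chi(w)+\dim\fb_{w-d-e}-\dim\fa_w$. So $\xi(w)\geqslant\chi(w)$ if $\fa_w=0$, and we may assume that $F_w$ is defined. Put $u:=w-\deg F_w\geqslant0$. By \eqref{Ja} and Lemma \ref{mult},
\begin{equation}\label{two}
\dim\fb_{w-d-e}\geqslant\ell(u+\deg F_w^{\rm red}-d-e),\qquad\dim\fa_w\leqslant\ell(u).
\end{equation}
Hence $\xi(w)\geqslant\chi(w)$ whenever
\begin{equation}\label{semi}
\deg F_w^{\rm red}-d-e\ \text{ is the degree of a monomial.}
\end{equation}
Note that every irreducible form other than $x$ and $y$ has degree divisible by $de$.

(i) If $w<\min(\alpha,\beta)$, then $xy$ divides $F_w$ and \eqref{semi} holds. Let $\beta\leqslant w<\alpha$. Then $y$ divides $F_w$, and \eqref{semi} holds unless $F_w$ is a power of $y$. In that case the first bound in \eqref{two} is $\ell(u-d)$. It equals $\ell(u)$ if $e\nmid w$, and $\ell(u)-1$ if $e\mid w$. In the latter case (Y) gives $y^{w/e}\notin\fa$, so $\dim\fa_w\leqslant\ell(u)-1$. Thus $\xi(w)\geqslant\chi(w)$. If $\rho=3$, we may lose $1$ at this last step, but then $\chi(w)=2$. The case $\alpha\leqslant w<\beta$ is symmetric and uses (X).

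(ii) Here $F_w$ is nonconstant and prime to $xy$. If $d=1$, then $\deg F_w^{\rm red}\geqslant2e$ by Lemma \ref{choice}(ii), and \eqref{semi} holds. Let $d\geqslant2$ and $\deg F_w=jde$. Since $\ell(i+de)=\ell(i)+1$ for $i\geqslant0$, we obtain from \eqref{two}
\[
\xi(w)\geqslant\bigl(\ell(w)-\ell(u)\bigr)-\bigl(\ell(w-d-e)-\ell(u+de-d-e)\bigr)=j-(j-1)=1.
\]

(iii) By Lemma \ref{mult} we have $R_{w-d-e}\subseteq\J^-(\fa)$, so the first two claims follow from \eqref{Ja}. The rings $R/(\fa,x)$ and $R/(\fa,y)$ vanish in degrees $\geqslant M$. So multiplications by $x$ and by $y$ map $(R/\fa)_w$ onto $(R/\fa)_{w+d}$ and $(R/\fa)_{w+e}$. \eop

\section{\bf Upper bounds for \boldmath$\Xi$}

\begin{nothing}
We now show, case by case, that
\begin{equation}\label{goal}
\Xi<U_n(\rho).
\end{equation}
We use the following values, obtained by listing monomials in order of degree:
\[
\begin{array}{c|ccccccccccc}
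n&10&11&12&13&14&15&16&17&18&19&20\\\hline
s_1(n)&20&24&28&32&36&40&45&50&55&60&65\\
s_2(n)&28&33&38&44&50&56&62&69&76&83&90\\
s_3(n)&33&39&45&52&59&66&74&82&90&99&108
\end{array}
\]
and also $s_{5/4}(20)=72.5$ and $s_{3/2}(20)=79$.
\end{nothing}

\begin{nothing}\label{rho1}{\it Case $\rho=1$.}

We have $\xi(0)=1$ and $\xi(1)=\dim(R/\fa)_1\geqslant1$, so $n\geqslant2$. By Lemma \ref{xi}, $\xi(w)\geqslant2$ for $0<w<M'$, and $\xi$ is nonincreasing for $w\geqslant M'$.

Suppose that $\xi(w)=\xi(w+1)=1$ with $w\geqslant M'$. Then some nonzero linear form annihilates $(R/\fa)_w$, and therefore divides all of $\fa_{w+1}$. This contradicts Lemma \ref{choice}(ii). So $\xi(w)\geqslant2$ for all positive $w$ below the largest element of the support of $\xi$. Hence $\Xi$ is at most the sum of the first $n$ terms of $0,1,1,2,2,\ldots$, and
\[
\Xi\leqslant\lfloor n^2/4\rfloor<s_1(n)+2(n-1)=U_n(1)\qquad\text{for }2\leqslant n\leqslant20.
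\]
\end{nothing}

\begin{nothing}\label{rho3}{\it Case $\rho=3$.}

The ideal $\fa$ contains no form $y-\gamma x^3$, since otherwise $\J^-(\fa)=R$, contrary to \eqref{Ja}. So $\beta>3$, and (X) shows that $\fa$ vanishes in degrees $\leqslant3$. Thus $\xi(3)=2$ and $n\geqslant5$. By Lemma \ref{xi} the support of $\xi$ is an interval. Therefore
\[
\Xi\leqslant\binom{n-1}2+3<s_3(n)+4(n-1)-3=U_n(3)\qquad\text{for }5\leqslant n\leqslant20.
\]
\end{nothing}

\begin{nothing}\label{mid}{\it Case $1<\rho<3$.}

Put $m:=M'-1$ and $\theta:=\rho/(1+\rho)$. Let $\cH$ be the multiset that contains $(w-m)/d$ with multiplicity $\xi(w)$ for each $w>m$. Let $r$ be the number of its elements and $T$ their sum. Finally, put $\epsilon:=0$ if $\rho<5/4$, and $\epsilon:=1/2$ otherwise.
\end{nothing}

\begin{lemma}\label{estimate}\
\begin{enumerate}
\item[\rm(i)] $n\geqslant10$ and $r\leqslant6$. If $r=6$, then $n=20$ and $\rho\neq2$.
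\item[\rm(ii)] If $r\geqslant1$, then $\rho\in[\frac{10}9,\frac{10}7]\cup[\frac32,\frac{13}7]\cup[2,3)$.
\item[\rm(iii)] $\Xi\leqslant\frac12\theta n^2-\frac12\theta(r-1)_+^2+T+\epsilon$.
\end{enumerate}
\end{lemma}

\prf Write $\xi(<w)$ for $\sum_{i<w}\xi(i)$, and similarly for $\chi$. If $d\geqslant2$, then the sum of $\chi$ over $L\geqslant2$ consecutive positive integers is at most $\lceil L/2\rceil+\lceil L/3\rceil\leqslant L$. So by Lemma \ref{xi},
\begin{equation}\label{dom}
\xi(<w)\geqslant\chi(<w)\quad\text{for }w\leqslant M',
\end{equation}
with one possible exception: if $d\geqslant2$ and $M'>M$, the inequality may fail by $1$ at $w=M+1$. In that situation $F_M$ has a multiple factor prime to $xy$, so $M\geqslant2de$. Then $20\geqslant\chi(<M)\geqslant2(d+e)-1$, and hence $\rho\geqslant5/4$.

(i) By Lemma \ref{xi}(iii) there are at least $n$ pairs of positive integers $(i,j)$ with $id+je\leqslant m$. Put $a:=\lceil m/d\rceil$, $b:=\lceil m/e\rceil$, and $q:=a+b-1=\chi(<m)$. It follows from \eqref{dom} that
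\begin{equation}\label{rq}
r\leqslant n-q,\quad\text{with strict inequality if }d=1.
\end{equation}
The above pairs satisfy $i/a+j/b\leqslant1$. If $a>b$, then $\gcd(a,b)\leqslant a-b$, so their number is at most
\[
\tfrac12\bigl((a-1)(b-1)+\gcd(a,b)-1\bigr)\leqslant\tfrac12b(a-2).
\]
If $a=b$, then they satisfy $i+j<a$, so their number is at most $\frac12(a-1)(a-2)$. In both cases $8n\leqslant(q-1)^2$. Hence $0\leqslant r\leqslant n-q\leqslant n-1-\sqrt{8n}$, which together with \eqref{rq} gives (i).

(ii) We may assume that $d\geqslant2$. We claim that $M\geqslant de$. Otherwise each degree $\leqslant M$ contains at most one monomial, so $x^{\alpha/d}$ and $y^{\beta/e}$ lie in $\fa$. Then (X) and (Y) give $\alpha=\beta$, and this number is divisible by $de$, a contradiction.

Thus $m\geqslant de-1$, so $a\geqslant e$ and $b\geqslant d$. By \eqref{rq}, $d+e\leqslant n+1-r\leqslant20$. This leaves only the listed values of $\rho$.

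(iii) Summing \eqref{dom} over $w\leqslant m$, we obtain
\[
\sum_{w\leqslant m}(m-w)\xi(w)+d\epsilon\geqslant
\sum_{i\geqslant0}(m-id)_++\sum_{j\geqslant0}(m-je)_+-m\geqslant\frac{m^2}{2d}+\frac{m^2}{2e}.
\]
Put $z:=n-m/d-m/e$. Then
\[
\Xi\leqslant\frac1d\Bigl(nm-\frac{m^2}{2d}-\frac{m^2}{2e}\Bigr)+\epsilon+T
=\tfrac12\theta(n^2-z^2)+\epsilon+T.
\]
By \eqref{rq} we have $z\geqslant n-q-1\geqslant r-1$; whence (iii). \eop

\begin{lemma}\label{strings}
Let $r\geqslant1$. Then $T$ does not exceed the following values:
\[
\begin{array}{cl|cccccc}
&&r=1&2&3&4&5&6\\\hline
{\rm I}&10/9\leqslant\rho<5/4&1&3&4&5&7&9.6\\
{\rm II}&5/4\leqslant\rho\leqslant10/7&1&3&4&5.3&7.5&10\\
{\rm III}&3/2\leqslant\rho\leqslant13/7&1&3&4&7&9&12.5\\
{\rm IV}&2\leqslant\rho<3&1&3&6&10&15&16
\end{array}
\]
\end{lemma}

\prf By Lemma \ref{xi}(iii), $\cH$ is a disjoint union of {\it strings} $h,h-1,h-2,\ldots$ ending in $(0,1]$. A string of length $j$ has sum at most $j(j+1)/2$. If $h\in\cH$ and $h>\rho$, then $h-\rho\in\cH$, and for $\rho\neq2$ this element lies in another string. Together with Lemma \ref{estimate}(i), this gives row IV.

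Let $\rho<2$ and let $h$ be the largest element of $\cH$. If the longest string has length $j\geqslant3$, then there is another string with top at least $h-\rho$, and so of length at least $j-2$. Suppose that $\rho<3/2$ and there are exactly two strings. Then one of the two tops is at most $\rho$: otherwise subtraction of $\rho$ would interchange their classes modulo ${\mathbb Z}$, and $2\rho$ would be an integer.

These remarks give the bounds for $r\leqslant3$. For $r=4,5,6$ we go through the possible lengths of the strings.

$r=4$. For $(3,1)$ we have $h\leqslant1+\rho$, so $T\leqslant3\rho+1$. For $(2,2)$ we have $T\leqslant6$, and $T\leqslant2\rho+2$ if $\rho<3/2$. Otherwise $T\leqslant5$.

$r=5$. For $(3,2)$ we have $T\leqslant9$. If $\rho<3/2$, then the two tops are at most $2\rho$ and $\rho$, so $T\leqslant8\rho-4$. For $(3,1,1)$ we have $T\leqslant3\rho+2$. Otherwise $T\leqslant7$.

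$r=6$. The lengths $(4,2)$ and $(3,3)$ do not occur if $\rho<3/2$. In general they give $T\leqslant5+4\rho$ (as $h\leqslant2+\rho$) and $T\leqslant12$. For $(3,2,1)$ we have $T\leqslant10$, and otherwise $T\leqslant9$.

It remains to treat $(3,2,1)$ in row I. If $h\leqslant2\rho$, then $T\leqslant6\rho+1<9$. If $h>2\rho$, then $\cH$ consists of $h$, $h-1$, $h-2$, $h-\rho$, $h-1-\rho$, $h-2\rho$. So $T\leqslant14-4\rho<9.6$. \eop

\begin{nothing}\label{finish}
Put $\sigma_n(\rho):=U_n(\rho)-\frac12\theta n^2$. By Lemma \ref{estimate}(iii), inequality \eqref{goal} follows from
\begin{equation}\label{last}
\sigma_n(\rho)>\Theta,\qquad\text{where }\Theta:=T-\tfrac12\theta(r-1)_+^2+\epsilon.
\end{equation}
If $r=0$, then $\Theta\leqslant1/2$. In rows I--IV we have $\theta\geqslant\frac{10}{19},\frac59,\frac35,\frac23$, respectively. So Lemma \ref{strings} gives
\begin{equation}\label{Theta}
\Theta\leqslant3.03,\quad3.56,\quad5.5,\quad10.17,\quad\text{respectively},
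\end{equation}
and $\Theta\leqslant4.8$ if $\rho<2$ and $r\leqslant5$. To bound $\sigma_n(\rho)$ from below, we use the concavity of $s_\rho(n)$ and replace it by a linear interpolation.

(a) Let $2\leqslant\rho<3$. The resulting lower bound increases with $\rho$, since its derivative is at least $s_3(n)-s_2(n)+n-3-n^2/18>0$. Hence, for $10\leqslant n\leqslant20$,
\[
\sigma_n(\rho)\geqslant s_2(n)+3n-4-n^2/3>12.
\]

(b) Let $1<\rho<2$ and $10\leqslant n\leqslant19$, so that $r\leqslant5$. With $u:=s_2(n)-s_1(n)$ we have
\begin{align*}
\sigma_n(\rho)&\geqslant s_1(n)-2u+2-\frac{n^2}2+(n-2+u)(1+\rho)+\frac{n^2}{2(1+\rho)}\\
&\geqslant s_1(n)-2u+2-\frac{n^2}2+n\sqrt{2(n-2+u)}.
\end{align*}
The last expression exceeds $5.4$ for $n=19$, and $7.8$ for $10\leqslant n\leqslant18$.

(c) Let $1<\rho<2$ and $n=20$. On the intervals $[1,\frac54]$, $[\frac54,\frac32]$, $[\frac32,2]$, the function $\sigma_{20}(\rho)$ is at least
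\[
55+48\rho-200\theta,\qquad60+44\rho-200\theta,\qquad66+40\rho-200\theta,
\]
respectively. These bounds exceed $2.9$ throughout, which settles $r=0$. They increase for $\rho\geqslant10/9$. Evaluating at $\frac{10}9,\frac54,\frac32$, we get $\sigma_{20}(\rho)\geqslant3.07$, $3.88$, $6$ in rows I, II, III, respectively.

Comparison with \eqref{Theta} and the bound following it proves \eqref{last} in all cases.
\end{nothing}

\section{\bf Proofs of Theorems \ref{main}, \ref{nested}, and \ref{ineq}}

\begin{nothing}{\it Proof of Theorem {\rm\ref{ineq}}.}
If the theorem were false, we could choose $v$ as in Subsection \ref{setup}, and the coordinates and weights as in Lemma \ref{choice}. Then $\Xi\geqslant U_n(\rho)$ by Lemma \ref{twist}. This contradicts \eqref{goal}, which was proved in Subsections \ref{rho1}, \ref{rho3}, and \ref{finish}. \quad$\square$
\end{nothing}

\begin{nothing}{\it Proof of Theorem {\rm\ref{nested}}.}
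The schemes $S^{[N,N+n]}$ for different smooth surfaces have the same completed local rings, so we may take $S=\A^2$. Condition (b) of Lemma \ref{criterion} is symmetric in $n$ and $N$. So the two claims follow from that lemma, Theorem \ref{ineq}, and Example \ref{ex}. \quad$\square$
\end{nothing}

\begin{nothing}{\it Proof of Theorem {\rm\ref{main}}.}
The morphisms $Z\leftarrow\widetilde Z\to\C_n$ are smooth. Hence a point of $\widetilde Z$ lies over a rational singularity of $Z$ if and only if it lies over a rational singularity of $\C_n$. If $n\geqslant21$, take $N=36$; then $\C_n$ has a nonrational singularity by Theorem \ref{nested}.

Let $n\leqslant20$. By Theorem \ref{nested} and Lemma \ref{smooth}(i), $\C_n$ has a rational singularity at $(0,0)$. The locus of nonrational singularities is closed and stable under scaling. Since it does not contain $(0,0)$, it is empty. \quad$\square$
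\end{nothing}

\begin{nothing}{\it Proof of Corollary {\rm\ref{cor}}.}
A $k[x,y]$-module of finite length and its infinitesimal deformations split according to the points of the support. So at a pair with multiplicities $n_1,\ldots,n_j$ the variety $\C_n$ is, up to a smooth factor, formally isomorphic to a germ of $\C_{n_1}\times\cdots\times\C_{n_j}$. This gives (i).

The variety in (ii) is an open subset of $\C_n$ containing the pair of identity matrices, and translation identifies the germ of $\C_n$ at this pair with its germ at $(0,0)$. This gives (ii).

The Quot scheme of a bundle of rank $j$ is \'etale locally the base of a ${\rm GL}_n$-torsor whose total space is open in $\C_n\times(k^n)^j$. This gives (iii). \quad$\square$
\end{nothing}

\begin{nothing}{\it Remark.}
We used \eqref{SY} only to know that the schemes involved are normal and Cohen--Macaulay. With Ginzburg's theorem \cite{G} in its place, the same proofs give the above statements for the normalizations of the underlying varieties.
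\end{nothing}

\end{document}
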